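\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\begin{document}
\title{Weighted Vector Addition Systems Run in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shortest runs of a fixed vector addition system with states (VASS) are
shown to have length linear in the distance between their endpoints,
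as conjectured by Jecker. We prove this for the weighted VASS of
Blondin, Finkel and McKenzie, and in a stronger form: the short run
keeps the weight of the original run and the exact sequence of its
visible transitions. Consequently every Petri net language, with silent
transitions and acceptance by a final marking, is accepted by its own
net in linear time. It thus belongs to NL and is context-sensitive.
For every fixed weighted VASS, reachability and coverability under any
Presburger ordering are in NL for unary inputs and in PSPACE for binary
inputs. The proof establishes a uniform bound for a continuous
relaxation and transfers it to integer runs by inserting and deleting
boundedly many loops.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The reachability problem for vector addition systems with states (VASS),
or equivalently Petri nets, was shown decidable more than forty years
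ago~\cite{May81,Kos82}. It is now known to be
Ackermann-complete~\cite{LS19,CO21,Ler21}. In 2016, while extending the
theory of well-structured transition systems to orderings that are not
well-founded, Blondin, Finkel and McKenzie~\cite{BFM17} introduced
\emph{weighted VASS}, which carry unguarded integer weights next to
their counters. They proved coverability decidable for this model under
a lexicographic ordering and proposed to investigate its complexity.
The model has since been studied as VASS with integer
counters~\cite{BCG26}.

The Ackermannian lower bounds use larger and larger systems. They leave
open how hard a \emph{single} system can be, although a protocol is
often fixed and only its numbers of processes or resources vary.
Czerwi\'nski~\cite{Cze22} posed this problem, and Jecker conjectured
that in every fixed VASS the length of a shortest run is linear in the
norms of its endpoints (see~\cite{Cze22,DHR24}). Draghici, Haase and
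Ryzhikov~\cite{DHR24} constructed a fixed VASS whose reachability
problem is PSPACE-hard for binary inputs. The published upper bounds
known to us depend on the dimension. Membership in PSPACE holds for VASS
of dimension two~\cite{BFGHM15} and was recently announced for VASS of
dimension three~\cite{3VASS} and for stateless systems of dimension
five~\cite{CFF26}. In dimension $d$, the bound is at level
$\mathbf F_d$ of the fast-growing hierarchy~\cite{FYZ24}. A linear bound
on runs was obtained by Leroux~\cite{Ler19} for configurations that are
reachable from each other.

Our main contribution is a proof of Jecker's conjecture, in a form that
also accounts for weights and for an input word. Declare some
transitions visible, and call the sequence of visible transitions of a
run its \emph{trace}.

\begin{thm}\label{thm:main}
For every weighted VASS there is a constant $C$ with the following
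property. If some run from $p(s)$ to $q(t)$ has weight $w$ and trace
$u$, then some run from $p(s)$ to $q(t)$ has weight $w$, trace $u$ and
length at most
\[
 C\,\bigl(1+\norm{t-s}+\norm{w}+|u|\bigr).
\]
\end{thm}

The bound is optimal up to the constant, since a transition has a
bounded effect.

Our second contribution concerns languages. Petri net languages without
silent transitions are context-sensitive~\cite{Pet76}, and silent
transitions strictly increase the expressive power~\cite{Gre78}. By
Theorem~\ref{thm:main}, linearly many silent steps always suffice. Every
Petri net language is therefore in NL, and in particular
context-sensitive. We know of no earlier proof of either inclusion. Our
third contribution is the complexity of reachability and coverability
for a fixed weighted VASS, under any Presburger-definable ordering,
whether or not it has infinite antichains.

The proof is an induction on the number of counters. As in Rackoff's
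argument~\cite{Rac78}, a counter that is large enough need not be
tested. Its final value must however remain exact, so it turns into a
weight. Weighted VASS are thus needed even for the unweighted statement.
Most of the work takes place in a continuous model, related to
continuous Petri nets~\cite{FH15,BH17}, in which runs can be averaged.
There we prove an error bound in the sense of Hoffman~\cite{Hof52} whose
constant does not depend on the number of steps. We then show that a
continuous run can be concentrated on boundedly many steps, which allows
us to return to the integers.

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:flows}
introduces the continuous model and proves the two results just
mentioned. Section~\ref{sec:linear} proves Theorem~\ref{thm:main}, and
Section~\ref{sec:conseq} draws its consequences for languages and
complexity. Section~\ref{sec:conc} lists questions that remain open.

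\section{Preliminaries}\label{sec:prelim}

\subsection{Weighted VASS}

We write $[d]=\{1,\dots,d\}$. All norms are $\ell_1$-norms, and
$\len(f)$ is the sum of the entries of a vector $f$. Thus
$\len(f)\le\norm f$, with equality if $f\ge0$. Cones are convex and
contain $0$, but need not be closed. We use Carath\'eodory's theorem in
its conic form: a nonnegative combination of vectors of $\R^n$ is a
nonnegative combination of at most $n$ of them.

A \emph{weighted VASS} $\V$ with $d$ counters and $k$ weights has a
finite set $Q$ of states and a finite set $T$ of transitions. Each
transition $e$ leads from a state to a state, has an \emph{effect}
$\Delta e\in\Z^d$ and a \emph{weight} $Ae\in\Z^k$, and is either
\emph{visible} or \emph{silent}. We extend $\Delta$ and $A$ linearly to
$\R^T$. A VASS is the case $k=0$.

A \emph{configuration} $p(x)$ consists of $p\in Q$ and $x\in\N^d$. A
\emph{run} is a sequence of configurations, each obtained from the
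previous one by following a transition and adding its effect. The
\emph{Parikh vector} $\Phi\in\N^T$ of a run counts its transitions. The
length of the run is $\norm\Phi$ and its weight is $A\Phi$.
In~\cite{BFM17} the accumulated weight is stored in the configuration,
which makes no difference. A \emph{variant} of a run is a run with the
same first configuration, last configuration and trace.

\subsection{Infinite and infinitesimal numbers}

Our compactness arguments are phrased in a nonstandard extension of the
reals, obtained as an ultrapower; see~\cite{Gol98}. Ordinary objects are
called \emph{standard}. An \emph{internal} object, such as a run of
infinite length, is represented by a sequence of standard ones. We use
two principles.
\begin{itemize}
\item \emph{Transfer}: a first-order statement with standard parameters
holds for standard objects if, and only if, it holds for internal ones.
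\item \emph{Overspill}: an internal property that holds for every
standard $n\in\N$ also holds for some infinite $n$.
\end{itemize}
We write $a=O(b)$ if $\norm a\le nb$ for some standard $n$, and $a=o(b)$
if $\norm a\le b/n$ for every standard $n\ge1$. A vector $a=O(1)$ is
\emph{finite}, and it is infinitely close to a unique standard vector
$\st(a)$. Each standard function of the paper, such as a constant
provided by a lemma, takes standard values at standard arguments.

\section{Beyond discrete runs: flows}\label{sec:flows}

Fix a family $\K$ of cones of $\R^n$ and real linear maps
$\Delta\colon\R^n\to\R^d$ and $A\colon\R^n\to\R^k$. Let $\kappa\ge1$ be
such that $\norm{\Delta f}+\norm{Af}\le\kappa\norm f$ for all $f$.

\begin{defi}
A \emph{schedule} is a sequence of \emph{steps}
$(K_1,b_1),\dots,(K_N,b_N)$ with $K_t\in\K$ and $b_t\in\R^d$. A
\emph{flow} over this schedule consists of vectors $f_t\in K_t$ and
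$x_0,\dots,x_N\in\R_{\ge0}^d$ such that
\[
 x_t=x_{t-1}+\Delta f_t+b_t\qquad(1\le t\le N).
\]
Its \emph{source} is $x_0$, its \emph{target} is $x_N$, its
\emph{weight} is $\sum_tAf_t$, its \emph{cost} is $\sum_t\norm{f_t}$ and
its \emph{load} is $\sum_t\norm{b_t}$. Two flows are \emph{equivalent}
if they have the same schedule, source, target and weight.
\end{defi}

The vectors $f_t$ are chosen freely, whereas the displacements $b_t$ are
imposed. The part of a flow between times $u$ and $v$ is a
\emph{window}. We write $w[u,v]$ and $\beta[u,v]$ for its weight and
load, and call $\norm{x_u}+\norm{x_v}$ its \emph{boundary}. Windows are
disjoint if they share no step. We will use three simple operations.
\begin{itemize}
\item \emph{Averaging.} A convex combination of flows over one schedule
is a flow over that schedule.
\item \emph{Subdivision.} A step $(K,b)$ can be split into
$(K,\theta b)$ and $(K,(1-\theta)b)$, where $0\le\theta\le1$. A flow over
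the finer schedule yields a flow over the original one at no greater
cost. We may thus cut a flow at real times, by linear interpolation.
\item \emph{Relaxation.} For $L\subseteq[d]$, an \emph{$L$-relaxed} flow
may take negative values on the counters of $L$. We view it as a flow
with $d-|L|$ counters, whose weight also records the coordinates of
$\sum_t\Delta f_t$ in $L$.
\end{itemize}

\subsection{Hoffman families}

We want every flow to be equivalent to a cheap one. The next definition
asks this of flows without counters.

\begin{defi}
The family $\K$ is a \emph{Hoffman family} if for every real linear map
$A$ on $\R^n$ there is $C$ such that the following holds. Whenever
$f_t\in K_t\in\K$ for $1\le t\le N$, there are $f'_t\in K_t$ with
$\sum_tAf'_t=\sum_tAf_t$ and
$\sum_t\norm{f'_t}\le C\norm{\sum_tAf_t}$.
\end{defi}

\begin{lem}\label{lem:ray}
A Hoffman family remains one when $\R^n$ is embedded in a larger space,
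and when a finitely generated cone is added to it.
\end{lem}

\begin{proof}
The first claim is immediate. A finitely generated cone is a sum of
rays, so it suffices to add one ray $\R_{\ge0}g$. Gather all uses of the
ray into one term $\lambda g$ with $\lambda\ge0$, and let
$z=\sum_tAf_t+\lambda Ag$, where the $f_t$ lie in the old cones. If
$Ag=0$, discard $\lambda g$ and apply the Hoffman property.

Otherwise apply it to $A$ taken modulo the line $\R Ag$. This gives
$f'_t$ and $\lambda'\in\R$ with $\sum_tAf'_t+\lambda'Ag=z$, where
$\sum_t\norm{f'_t}$, and hence $|\lambda'|$, is at most a constant times
$\norm z$. If $\lambda'\ge0$ we are done. If $\lambda'<0$, some convex
combination of the two solutions does not use $g$, and we apply the
Hoffman property to it with the map $A$.
\end{proof}

\subsection{Cheap flows}

\begin{thm}\label{thm:flow}
Let $\K$ be a Hoffman family. For all $\Delta$ and $A$ there is $C$ such
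that every flow with source $s$, target $t$, weight $w$ and load $\beta$
is equivalent to a flow of cost at most
$C(\norm{t-s}+\norm w+\beta)$.
\end{thm}

The point is that $C$ does not depend on the schedule. We first record
what the case of fewer counters provides. The \emph{triple} of a flow
consists of its source, target and weight.

\begin{lem}\label{lem:tools}
Let $d\ge1$. Assume Theorem~\ref{thm:flow} for all Hoffman families, all
numbers of weights, and fewer than $d$ counters. Then the following hold
over any Hoffman family.
\begin{enumerate}
\item Consider flows with $d'<d$ counters, and a linear subspace $Y$ of
the space of triples. There is $C$ such that, for every flow with triple
$v$ and load $\beta$, some flow over the same schedule has its triple in
$v+Y$, and has cost and source norm at most $C(\dist(v,Y)+\beta)$.
\item There are $\eta_0>0$ and $C$ such that the conclusion of
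Theorem~\ref{thm:flow} holds for all flows with $d$ counters that satisfy
$\norm{t-s}+\norm w+\beta\le\eta_0\norm s$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Add $2d'$ coordinates to $\R^n$. Prepend a step that adds an
arbitrary nonnegative vector to the counters, and append a step that
removes one. By Lemma~\ref{lem:ray} the family is still a Hoffman
family. The given flow becomes a flow from $0$ to $0$. Define the new
weight by applying a linear map with kernel $Y$ to the triple formed by
the added vector, the removed vector and the old weight. Now apply
Theorem~\ref{thm:flow}.

(2) Relax a counter $i$ with $s(i)\ge\norm s/d$ and apply
Theorem~\ref{thm:flow}. In the resulting flow, counter $i$ moves by at
most a constant times $\norm{t-s}+\norm w+\beta$. It stays nonnegative
if $\eta_0$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We use induction on $(d,k)$ in the lexicographic order, for all Hoffman
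families at once. The case $d=0$ is the definition. Let $d\ge1$. By
Lemma~\ref{lem:tools}(2), it suffices to bound the cost by a constant
times
\[
 \nu=\norm s+\norm t+\norm w+\beta .
\]
If $\nu=0$, the zero flow will do. Suppose that no constant works. By
transfer, there is an internal flow $\rho$ of cost $M$ such that
$0<\nu=o(M)$ and every equivalent flow costs at least $M-\nu$.

The \emph{excess} of a window is its cost minus the infimum of the costs
of the flows equivalent to it. The excesses of disjoint windows of
$\rho$ sum to at most $\nu$. In Steps 1 to 3 all times are integers.

\medskip\noindent\emph{Step 1: weights are controlled by boundaries.}
We claim that there is a standard $R$ such that every internal family of
disjoint windows $J$, with total boundary $e$, satisfies
\begin{equation}\label{eq:rate}
 \sum_J\norm{w(J)}\le R\,(e+\nu),
\end{equation}
where $w(J)$ is the weight of $J$. This is trivial if $k=0$. If the claim
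fails, then the largest ratio between the left-hand side and $e+\nu$ is
infinite. Sorting the windows by the signs of their weights, we find a
family whose total weight $g$ satisfies $e+\nu=o(\norm g)$. Let $\ell$
be the line spanned by $\st(g/\norm g)$.

Replace each window $[u,v]$ of this family by two steps with cone
$\{0\}$, imposing $-x_u$ and then $+x_v$. The resulting flow has weight
$w-g$ and load at most $\beta+e$. Apply the induction hypothesis to it
with the weights taken modulo $\ell$, so that there are $k-1$ of them.
We obtain a flow of cost $o(\norm g)$. It reaches each replaced window
with counters at least $x_u$, so we can put the windows back, shifted by
the surplus. The result is a flow over the schedule of $\rho$, from $s$
to $t$, of cost $O(M)$. Its weight lies in $w+\ell$ and equals
$g+o(\norm g)$.

The same construction applied to the complementary windows gives such a
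flow of weight $-g+o(\norm g)$. Applied to no window at all, it gives
such a flow of cost $O(\nu)$, hence of weight $O(\nu)$. Averaging the
third flow with an infinitesimal proportion of the first or the second
gives weight exactly $w$, at cost $o(M)$. This contradicts the choice of
$\rho$ and proves~\eqref{eq:rate}.

\medskip\noindent\emph{Step 2: choice of a window.}
Call a window $[u,v]$ \emph{heavy} if
\[
 \norm{w[u,v]}+\beta[u,v]>(R+1)(\norm{x_u}+\norm{x_v}).
\]
Select heavy windows from left to right. Each time, among those that
start at or after the end of the previous one, take one that ends first.
By~\eqref{eq:rate}, their total boundary $e$ satisfies
$(R+1)e\le R(e+\nu)+\nu$, so $e=O(\nu)$.

Cut $\rho$ at both ends of every selected window. Using~\eqref{eq:rate}
again, the boundaries, weight norms, loads and excesses of all the
pieces sum to $O(\nu)$. For some piece of positive cost, these four
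quantities are therefore infinitesimal compared with its cost. From now
on $\rho$ denotes this piece, with times $0,\dots,N$ and cost $M$. Its
boundary, weight, load and excess are $o(M)$. By the selection rule, no
window within $[0,N-1]$ is heavy.

\medskip\noindent\emph{Step 3: the counters become comparable with $M$.}
Let $H=\max_t\norm{x_t}$. We show that $M=O(H)$. To each time $t<N$
associate the point $(x_t,w[0,t],\beta[0,t])$. Let $a$ be a power of
two, possibly with negative exponent. As there is no heavy window, the
points with $a\le\norm{x_t}<2a$ form a set of diameter $O(a)$. Divide
this set into \emph{cells} of diameter at most $\eta_0a$. The number of
cells is bounded by a standard constant independent of $a$. The points
with $x_t=0$ all coincide, and form one more cell.

Put $t_0=0$. Given $t_j<N$, let $t'_j$ be the last time before $N$ in
the cell of $t_j$, and put $t_{j+1}=t'_j+1$. No cell is used twice, so
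summing a geometric series gives $\sum_j\norm{x_{t_j}}=O(H)$.

By Lemma~\ref{lem:tools}(2), the window $[t_j,t'_j]$ is equivalent to a
flow of cost $O(\norm{x_{t_j}})$. By the Hoffman property for the map
$(\Delta,A)$, the single step $[t'_j,t_{j+1}]$ is equivalent to one whose
cost is at most a constant times the sum of its boundary, weight norm
and load. This is $O(\norm{x_{t_j}}+\norm{x_{t_{j+1}}})$ when
$t_{j+1}<N$, because the step is not heavy. For the last step it is
$O(H)+o(M)$. All these constants are independent of $j$. Hence $\rho$ is
equivalent to a flow of cost $O(H)+o(M)$. Since its excess is $o(M)$, we
get $M=O(H)$.

\medskip\noindent\emph{Step 4: the limit curve.}
We now allow real times, and put $Z(t)=(x_t,w[0,t])$. For standard
$\tau\in[0,1]$, let $t(\tau)$ be the first time at which the cost reaches
$\tau M$, and let
\[
 \bar Z(\tau)=(\bar x(\tau),\bar w(\tau))=\st\bigl(Z(t(\tau))/M\bigr).
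\]
The load is $o(M)$, so $\bar Z$ is continuous and
$\bar x(0)=\bar x(1)=0$. By Step 3, $\bar x$ is not identically zero.
At integer times we have
$\norm{w[0,t]}\le(R+1)\norm{x_t}+o(M)$. This extends to real times,
because the norm is linear on nonnegative vectors. Thus
\begin{equation}\label{eq:wbar}
 \norm{\bar w(\tau)}\le(R+1)\norm{\bar x(\tau)}.
\end{equation}
Let $(\tau_0,\tau_1)$ be a maximal interval on which $\bar x\ne0$. Then
$\bar Z(\tau_0)=\bar Z(\tau_1)=0$.

Say that $[\tau,\tau']$ is \emph{contractible} if, for some
$\lambda=M+o(M)$, there is a flow of cost $o(M)$ over the schedule of
$[t(\tau),t(\tau')]$ that leads
\[
 \text{from}\quad Z(t(\tau))-\lambda\bar Z(\tau)\quad\text{to}\quad
 Z(t(\tau'))-\lambda\bar Z(\tau').
\]
This means that its source and target are the counter parts of these two
vectors, and that its weight is the difference of their weight parts.
Averaging with the original window, we can replace $\lambda$ by any
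smaller number of the form $M+o(M)$. Hence a union of finitely many
consecutive contractible intervals is contractible.

We will show that $[\tau_0,\tau_1]$ is contractible. Its window, which
costs $(\tau_1-\tau_0)M$, is then equivalent to a flow of cost $o(M)$.
This contradicts the bound on the excess and finishes the proof.

\medskip\noindent\emph{Step 5: the middle of the interval.}
Let $\tau_0<\tau<\tau'<\tau_1$. By compactness, $[\tau,\tau']$ splits
into finitely many intervals, on each of which some coordinate of
$\bar x$ stays positive. So assume that counter $i$ is at least $cM$
throughout the window, for a standard $c>0$.

Relax counter $i$. Let $v$ be the triple of the relaxed window and let
$m=\st(v/M)$. Lemma~\ref{lem:tools}(1) with $Y=\R m$ gives a relaxed flow
of cost $o(M)$ whose triple $v-\lambda m$ is $o(M)$. Then
$\lambda=M+o(M)$ if $m\ne0$, and we may take $\lambda=M$ if $m=0$. Start
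counter $i$ at the $i$th coordinate of
$Z(t(\tau))-\lambda\bar Z(\tau)$. It stays within $o(M)$ of zero.
Averaging with a large enough infinitesimal proportion of the original
window makes it nonnegative. Thus $[\tau,\tau']$ is contractible.

\medskip\noindent\emph{Step 6: the two ends.}
It remains to find $\tau>\tau_0$, arbitrarily close to $\tau_0$, such
that $[\tau_0,\tau]$ is contractible. The other end is treated by
reversing time, which negates $\Delta$, $A$ and the $b_t$.

Let $z$ be a limit point of $\bar Z(\tau)/\norm{\bar Z(\tau)}$ as $\tau$
decreases to $\tau_0$. By~\eqref{eq:wbar}, the set $L$ of counters on
which $z$ is positive is nonempty. We work with $L$-relaxed flows, and
$z$ lies in the space of their weights. Let $\eta>0$ be a small standard
number, depending on $z$ but not on $\tau$. Choose $\tau$ such that
\[
 m=\bar Z(\tau)\quad\text{satisfies}\quad\norm{m-az}\le\eta a,
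 \qquad\text{where }a=\norm m>0 .
\]
Put $v=t(\tau)$ and $r=Z(v)-Mm$. Both $r$ and the load $\beta$ of $\rho$
are $o(M)$. By overspill there is a time $u\ge t(\tau_0)$ such that
$[t(\tau_0),u]$ costs $o(M)$ and
\[
 Z(u)=\mu z+o(\mu),\qquad 0<\mu=o(M),\qquad\norm r+\beta=o(\mu).
\]
We construct two relaxed flows over the schedule of $[u,v]$, both
starting from $Z(u)$.

For the first, apply Lemma~\ref{lem:tools}(1), letting the source stay
fixed and the final value vary in the span of $m$ and $z$. At time $u$
the counters outside $L$ are $o(\mu)$, and
$Z(v)-Z(u)=Mm-\mu z+o(\mu)$. So the distance in that lemma is $o(\mu)$,
and we get a relaxed flow $\rho_1$ of cost $o(\mu)$. Its final value
differs from $Z(u)$ by $o(\mu)$, and from $Z(v)$ by a combination of $m$
and $z$. It can therefore be written
\[
 Z_1=r+\alpha m+\mu_1z,\qquad\alpha=o(\mu),\quad\mu_1=\mu+o(\mu),
\]
where we take $\alpha=0$ if $m$ is parallel to $z$.

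For the second, apply the same lemma, letting the final value vary only
along $z$. We get a relaxed flow $\rho_2$ of cost at most $C_1\eta aM$,
where $C_1$ does not depend on $\eta$ or $\tau$. Its final value is
\[
 Z_2=r+Mm-\lambda_2z
\]
for some $\lambda_2$, and $\norm{Z_2}\le\kappa C_1\eta aM+o(M)$. For
small $\eta$ this forces $\lambda_2\ge aM/2$.

Let $\theta=\mu_1/(\mu_1+\lambda_2)$, so that $\theta\le3\mu/(aM)$. In
the average $(1-\theta)\rho_1+\theta\rho_2$ the multiples of $z$ cancel.
Its final value is
\[
 r+\bigl((1-\theta)\alpha+\theta M\bigr)m=Z(v)-\lambda m,
 \qquad\text{with }\lambda=M+o(M).
\]
Its cost is at most $(3C_1\eta+o(1))\mu$. Each counter $i\in L$ starts
at $\mu z(i)+o(\mu)$ and moves by at most $(3\kappa C_1\eta+o(1))\mu$.
It stays nonnegative provided that $3\kappa C_1\eta<z(i)$, which we
ensure when choosing $\eta$. So the average is a genuine flow. Preceded
by the window $[t(\tau_0),u]$, it shows that $[\tau_0,\tau]$ is
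contractible.
\end{proof}

\subsection{Sparse flows}

Our second tool concentrates a flow on boundedly many steps, at the
price of a little more load. The choice of cuts in its proof is Baker's
shifting technique~\cite{Bak94}, applied recursively in the manner of
Dvo\v r\'ak and Sereni~\cite{DS20}. The \emph{size} of a flow is
$\kappa$ times its cost, plus its load.

\begin{lem}\label{lem:sparse}
For all $n$, $d$ and $\varepsilon>0$ there is $n_0$ with the following
property. Consider a flow of size $S$ and load $\beta$ in which every
$f_t$ is nonnegative. There are numbers $\lambda_t\ge0$, at most $n_0$
of them nonzero, and vectors $x'_t\in\R_{\ge0}^d$ such that:
\begin{enumerate}
\item $\sum_t\lambda_tf_t=\sum_tf_t$;
\item $x'_0=x_0$, $x'_N=x_N$, and $x'_t(i)=0$ whenever $x_t(i)=0$;
\item $\sum_t\norm{x'_t-x'_{t-1}-\lambda_t\Delta f_t}\le
\beta+\varepsilon S$.
\end{enumerate}
\end{lem}

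\begin{proof}
We call the sum in (3) the new load. Since the $f_t$ are nonnegative,
(1) implies that the cost is preserved. We use induction on $d$. For
$d=0$ the lemma is Carath\'eodory's theorem. Let $d\ge1$ and let $r$ be
an integer with $5/r\le\varepsilon$.

Suppose first that some counter $i$ is positive at all times other than
$0$ and $N$. Cut the flow greedily into at most $2r+1$ pieces, each of
which is a single step or has size at most $S/r$. Keep the single steps.
Apply the induction hypothesis, with parameter $1/r$, to the other
pieces and the counters other than $i$. Let
\[
 y_t=x_0(i)+\sum_{j\le t}\bigl(\lambda_j\Delta f_j+b_j\bigr)(i).
\]
We have $y_t=x_t(i)$ at the ends of each piece, so $y_t\ge-S/r$
throughout. Put $x'_t(i)=y_t+S/r$ for $0<t<N$. The new load is at most
$\beta+3S/r$.

In general, cut the flow into \emph{rounds}. A round starting at time
$u$ ends at the first time $v>u$ such that every counter vanishes at
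some time of $(u,v]$, or at $N$ if there is no such time. The preceding
case applies to each round, and we apply it. At the end $v<N$ of a
round, $\norm{x_v}$ is at most the size of that round. Hence we can
select the end of every $r$th round, starting at a suitable one among
the first $r$, so that the norms $\norm{x_v}$ at the selected times
$v<N$ sum to at most $S/r$. Setting $x'_v=0$ at these times adds at most
$2S/r$ to the new load.

The selected times cut the flow into blocks of at most $r$ rounds. Each
block other than the first and the last now starts and ends at $0$, so
its $\lambda_t$ and $x'_t$ can be multiplied by any nonnegative factor.
By Carath\'eodory's theorem we can choose these factors, at most $n+1$
of them nonzero, so that neither $\sum_t\lambda_tf_t$ nor the new load
changes. The number of nonzero $\lambda_t$ is now bounded in terms of
$n$, $d$ and $r$.
\end{proof}

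\section{Linear runs for weighted VASS}\label{sec:linear}

We now show that a long run can be shortened by a bounded modification.
The induction requires real weights, for which the shortening holds on
average.

\begin{prop}\label{prop:improve}
Let $\V$ be a VASS with $d$ counters and let $A\colon\R^T\to\R^k$ be a
real linear map. There is $D\ge1$ such that the following hold for every
run from $p(s)$ to $q(t)$ whose Parikh vector $\Phi$ and trace $u$
satisfy
\[
 \norm\Phi\ge D\,\bigl(1+\norm s+\norm t+\norm{A\Phi}+|u|\bigr).
\]
\begin{enumerate}
\item There is a convex combination $\Phi'$ of Parikh vectors of variants
of the run, each within distance $D$ of $\Phi$, such that
$A\Phi'=A\Phi$ and $\norm{\Phi'}\le\norm\Phi-1/D$.
\item If $A$ has integer coefficients, then the run has a shorter variant
with the same image under $A$.
\end{enumerate}
\end{prop}

\subsection{Cones of loops}

For $F\subseteq[d]$, let $\V_F$ be the VASS obtained from $\V$ by keeping
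only the silent transitions and the counters in $F$. For $q\in Q$ and
$c\in\N^F$, an \emph{$(F,q,c)$-loop} is a run of $\V_F$ from $q(c)$ to
$q(c)$. Let $K(F,q,c)\subseteq\R^T$ be the cone generated by the Parikh
vectors of these loops.

\begin{exa}
Take two states $p,q$ with a transition in each direction. Let a
transition from $p$ to $p$ move a token from counter 1 to counter 2, and
let a transition from $q$ to $q$ move it back. A loop at $p(B,0)$ moves
at most $B$ tokens forward per visit to $q$, and this ratio is attained.
So a single VASS can have infinitely many distinct cones of loops, and
Lemma~\ref{lem:ray} alone does not show that they form a Hoffman family.
\end{exa}

\begin{lem}\label{lem:loops}
Assume Proposition~\ref{prop:improve} for fewer than $d$ counters. Then,
for every VASS with $d$ counters, the cones $K(F,q,c)$ with $F\ne[d]$
form a Hoffman family.
\end{lem}

\begin{proof}
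Suppose that the property fails for a map $A$ into $\R^k$. By transfer
and scaling, there are an internal list of such cones and a vector
$z=o(1)$ such that the infimum of $\sum_t\norm{f_t}$, over all choices of
$f_t$ in the listed cones with $\sum_tAf_t=z$, is $1$. Take a choice of
cost $1+o(1)$. By Carath\'eodory's theorem applied to $(A,\len)$, we may
assume that it has the form $\sum_j\mu_jh_j$ with at most $k+1$ terms,
where $h_j\ne0$ is the Parikh vector of an $(F_j,q_j,c_j)$-loop. Put
\[
 a_j=\st(\mu_j\norm{h_j}),\qquad m_j=\st(h_j/\norm{h_j}).
\]
Then $\sum_ja_j=1$, $\len(m_j)=1$ and $A\sum_ja_jm_j=0$.

Fix $j$. Repeating the loop and dividing $\mu_j$ accordingly, we may
assume that $1+\norm{c_j}=o(\norm{h_j})$. Let $\pi$ be a standard linear
map with kernel $\R m_j$, so that $\pi h_j=o(\norm{h_j})$. Apply
Proposition~\ref{prop:improve}(1) to $\V_{F_j}$, to $\pi$ and to the
loop. Apply it again to every variant obtained, and so on,
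$\lfloor\gamma_0\norm{h_j}\rfloor$ times. Every Parikh vector that occurs
is within $D\gamma_0\norm{h_j}$ of $h_j$. So the hypothesis of the
proposition remains true throughout if the standard number $\gamma_0>0$
is small enough.

We obtain a convex combination of Parikh vectors of
$(F_j,q_j,c_j)$-loops. It has the same image under $\pi$ as $h_j$, and
its length is smaller by at least $\gamma\norm{h_j}$ for a standard
$\gamma>0$. By convexity,
\[
 h_j-\lambda m_j\in K(F_j,q_j,c_j)\qquad
 \text{for }0\le\lambda\le\gamma\norm{h_j}.
\]
Take $\gamma$ common to all $j$, and replace each $\mu_jh_j$ by
$\mu_jh_j-\frac\gamma2a_jm_j$, which lies in the same cone. The image
under $A$ is still $z$, and the cost has dropped by $\gamma/2$. This
contradicts the value of the infimum.
\end{proof}

\subsection{Shortening a run}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
We use induction on $d$. Let $\rho$ be an internal run of length $M$,
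with counter values $x_0,\dots,x_M$, such that
$1+\norm s+\norm t+\norm{A\Phi}+|u|=o(M)$. It suffices to prove (1) for
$\rho$ with some standard $D$, and to prove (2) for $\rho$. Indeed, if
the proposition failed, transfer would give a counterexample for an
infinite $D$, and it would be such a run.

\medskip\noindent\emph{Step 1: the family of cones.}
Consider the standard silent runs from a configuration to itself that
occur in $\rho$ at infinitely many disjoint places. Let
$E\subseteq\R^T$ be the linear span of their Parikh vectors. Choose
finitely many of these runs that span $E$, and call them \emph{basic
loops}. Note that $\Delta$ vanishes on $E$.

Let $\K$ consist of $\{0\}$, $E$ and all $K(F,q,c)$ with $F\ne[d]$. By
Lemmas~\ref{lem:loops} and~\ref{lem:ray}, it is a Hoffman family. (For
$d=0$ it consists of $\{0\}$ and $E$ only.) Let $C$ be the constant of
Theorem~\ref{thm:flow} for $\K$, $\Delta$ and $A$. Let $\varepsilon>0$
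be a standard number, small compared with $1/C$; we specify it in
Step~3.

\medskip\noindent\emph{Step 2: most of $\rho$ consists of recurring loops.}
For standard $B$, consider the standard part of
$\#\{(t,i):x_t(i)\le B\}/M$. This is a bounded nondecreasing function of
$B$. By overspill, there are therefore a standard $B$ and an infinite
integer $\omega$ such that fewer than $\varepsilon M$ times have a
counter value in $(B,\omega]$. Call the other times \emph{good}. The
\emph{type} of a good time is the triple $(F,q,c)$ where $F$ is the set
of counters of value at most $B$, $q$ is the state, and $c$ lists the
values on $F$. There are at most $|Q|(B+2)^d$ types. Choose a standard
$\ell$ with $|Q|(B+2)^d\le\varepsilon\ell$.

Cut $\rho$ into \emph{blocks} of $\ell$ steps, the last one possibly
shorter. All steps of a block that contains a visible transition are
declared \emph{exceptional}. Scan each other block from left to right.
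At a good time, jump to the last time of the same type in the block. The
factor jumped over, if nonempty, is a loop of that type. After the jump,
or at a time that is not good, declare the next step of the block
exceptional and move past it. Each type is used at most once per block,
so there are at most $2\varepsilon M+o(M)$ exceptional steps.

Choose an infinite multiple $\omega'$ of $\ell$ that is both $o(\omega)$
and $o(M)$, and group the blocks into \emph{epochs} of $\omega'$ steps,
the last one possibly shorter. The \emph{kind} of a loop consists of its
type and its sequence of transitions. The number of kinds is standard.
In each epoch, discard the loops whose kind occurs fewer than
$\sqrt{\omega'}$ times there, and declare their steps exceptional. This
concerns $o(M)$ steps. The retained loops thus cover at least
$(1-3\varepsilon)M$ steps, and each of them has infinitely many disjoint
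copies in its epoch. A retained loop with $F=[d]$ has its Parikh vector
in $E$.

\medskip\noindent\emph{Step 3: a cheaper flow.}
A \emph{cutting time} is an end of a retained loop or of an exceptional
step. At each cutting time put
\[
 \xi_t(i)=\max(x_t(i)-\omega,\,0).
\]
These vectors form a flow over $\K$, as follows. A retained loop of type
$(F,q,c)$ with Parikh vector $h$ gives a step with no imposed
displacement and with chosen vector $h$. Its cone is $K(F,q,c)$ if
$F\ne[d]$, and $E$ otherwise. This is consistent: at both ends of the
loop the counters in $F$ have values $c$ and the others exceed $\omega$,
so $\xi$ changes by $\Delta h$. An exceptional step gives a step with
cone $\{0\}$ that imposes the change of $\xi$.

This flow costs at least $(1-3\varepsilon)M$, and its boundary is
$o(M)$. Its load and its weight norm are at most $C_0\varepsilon M$,
where $C_0$ depends only on $\V$ and $A$. Apply
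Lemma~\ref{lem:sparse} to it, with the same $\varepsilon$. We obtain a
flow $\xi'$ with the same cost, source, target and weight. It vanishes
wherever $\xi$ does, and its load is at most $C_0\varepsilon M$ after
enlarging $C_0$. It uses only a standard number $r$ of the retained
loops. Let $h_1,\dots,h_r$ be their Parikh vectors in order of time,
$\lambda_1,\dots,\lambda_r$ their multipliers, and $K_1,\dots,K_r$ their
cones. Give all other steps of $\xi'$ the cone $\{0\}$.

By Theorem~\ref{thm:flow}, $\xi'$ is equivalent to a flow $\xi''$ of
cost at most $3CC_0\varepsilon M$. We choose $\varepsilon$ so that
$3CC_0\varepsilon<1-3\varepsilon$. Let $f_j\in K_j$ be the vectors used
by $\xi''$, and put $\delta_j=f_j-\lambda_jh_j$ and
$\delta=\sum_j\delta_j$.

Let $P$ be the set of pairs $(i,j)$ such that $\xi_t(i)=0$ at some
cutting time $t$ preceded by exactly $j$ of the $r$ loops. At such a
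time $\xi'_t(i)=0\le\xi''_t(i)$. Consequently
\begin{gather}
 \delta_j\in K_j-\R_{\ge0}h_j,\qquad\Delta\delta=0,\qquad
 \Delta(\delta_1+\dots+\delta_j)(i)\ge0\ \text{ for }(i,j)\in P,
 \label{eq:valid}\\
 A\delta=0,\qquad\len(\delta)<0.\label{eq:gain}
\end{gather}
The data $r$, $K_j$, $h_j$ and $P$ are standard. By transfer,
\eqref{eq:valid} and~\eqref{eq:gain} have a standard solution.

\medskip\noindent\emph{Step 4: back to the integers.}
Express this standard solution in terms of loops. If the $j$th loop has
type $(F,q,c)$ with $F\ne[d]$, write $\delta_j$ as a nonnegative
combination of finitely many standard $(F,q,c)$-loops, minus a
nonnegative multiple of $h_j$. If $F=[d]$, write $\delta_j$ as a real
combination of basic loops. Keep these loops fixed and let the
coefficients vary, subject to their sign conditions and
to~\eqref{eq:valid}. They range over a rational polyhedral cone
$\Gamma$.

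We claim that, for every standard integer point of $\Gamma$, the vector
$\Phi+\delta$ is the Parikh vector of a variant of $\rho$. We edit
$\rho$ as the coefficients prescribe. For an index $j$ with $F\ne[d]$,
insert the loops with positive coefficients at the start of a copy of
the $j$th loop, and delete the required number of other copies, all
within its epoch. Insert or delete basic loops at their occurrences in
$\rho$. There are infinitely many disjoint copies of each kind
available, so all these places can be chosen disjoint. The edited
sequence is a path with the same trace, and it has the same total effect
because $\Delta\delta=0$.

It remains to check that no counter becomes negative. At each time, the
edits made so far shift the counters by a standard vector, which we call
the offset. Fix an epoch and a counter $i$. If counter $i$ is infinite
throughout the epoch, then neither the offset nor a standard inserted
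loop can make it negative.

Otherwise it stays below $\omega$ throughout the epoch, since
$\omega'=o(\omega)$. Then $\xi(i)$ vanishes at the start of the epoch,
so the offset of $i$ is nonnegative there by~\eqref{eq:valid}. Moreover
$i\in F$ for every retained loop of the epoch. Hence no loop inserted or
deleted in the epoch changes the offset of $i$, which stays nonnegative.
Each inserted loop starts with counter $i$ at least at the value for
which it is a loop, so it keeps that counter nonnegative as well. This
proves the claim.

The cone $\Gamma$ is generated by finitely many integer points. So the
solution of~\eqref{eq:gain} is a nonnegative combination of standard
vectors by which Parikh vectors of variants differ from $\Phi$.
Normalizing the coefficients to have sum one gives (1) for a standard
$D$. If $A$ has integer coefficients, then~\eqref{eq:gain} is a rational
homogeneous system. Having a real solution in $\Gamma$, it has an
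integer one, which gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $n=1+\norm{t-s}+\norm w+|u|$. By
Proposition~\ref{prop:improve}(2), a shortest variant of weight $w$ has
length less than $D(1+\norm s+\norm t+\norm w+|u|)$, and hence less than
$D(n+2\norm s)$. This settles the case $d=0$, and we continue by
induction on $d$.

Choose a counter $i$ with $s(i)\ge\norm s/d$ and regard it as a weight.
The induction hypothesis gives a path of length at most $C'n$ with the
required endpoints, weight and trace, along which all counters other
than $i$ stay nonnegative. Let $\kappa$ bound the norm of the effect of a
transition. If $\norm s\ge d\kappa C'n$, then counter $i$ stays
nonnegative too. Otherwise $D(n+2\norm s)\le D(1+2d\kappa C')n$.
\end{proof}

\section{Languages, reachability and coverability}\label{sec:conseq}

Label the visible transitions of a VASS with letters, and fix an initial
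and a final configuration. The words that label the runs between them
form a \emph{Petri net language}. This is the most general of the
classical families, with arbitrary labelling and silent
transitions~\cite{Hac76}. It is also the family accepted by partially
blind multicounter machines without a time bound~\cite{Gre78}.

\begin{cor}\label{cor:lang}
For every labelled VASS there is $C$ such that every accepted word $u$
has an accepting run of length at most $C(|u|+1)$. Hence every Petri net
language belongs to $\mathrm{NL}$ and to $\mathrm{NTIME}(n)$, and is
context-sensitive.
\end{cor}

\begin{proof}
The bound is Theorem~\ref{thm:main}, as the endpoints are fixed. A
Turing machine guesses such a run. The counters and the number of steps
are linear in $|u|$, so they fit in logarithmic space. With each counter
kept in unary on its own tape, the machine runs in linear time and
space.
\end{proof}

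We next turn to the decision problems of~\cite{BFM17}. As there, we now
include the accumulated weight in the configurations, which thus range
over $Q\times\N^d\times\Z^k$. Given a relation $\sqsubseteq$ on these
configurations, $y$ is \emph{coverable} from $x$ if some $y'$ with
$y\sqsubseteq y'$ is reachable from $x$. Equality gives reachability.
Other examples of Presburger-definable relations are the lexicographic
ordering of~\cite{BFM17}, and the product ordering that is shown there
to have infinite antichains.

\begin{cor}\label{cor:cover}
Fix a weighted VASS and a Presburger-definable relation $\sqsubseteq$.
There is $C$ such that, whenever $y$ is coverable from $x$, this is
witnessed by a run of length at most $C(1+\norm x+\norm y)$.
Coverability is therefore in $\mathrm{NL}$ when $x$ and $y$ are written
in unary, and in nondeterministic linear space when they are written in
binary.
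\end{cor}

\begin{proof}
Presburger sets are finite unions of linear sets~\cite{GS66}. We may thus
fix the states, and assume that $(y,y')$ is required to lie in a set
$(b,b')+\sum_j\N\,(p_j,p'_j)$.

Build a weighted VASS whose weight is a pair $(W,W')$ of vectors of
$\Z^{d+k}$. In a first phase it simulates the given system, and records
in $W'$ the total change of the counters and weights. From the state of
$y'$ it may enter a second phase. There it can decrement any counter at
no weight, and subtract any $(p_j,p'_j)$ from $(W,W')$. A run from the
state and counters of $x$ that ends in the second phase with zero
counters and weight $(b-y,\,b'-x)$ consists of a covering run followed
by such steps, and every covering run extends to one. Now apply
Theorem~\ref{thm:main}. The complexity bounds follow by guessing the run
one step at a time.
\end{proof}

Together with the fixed PSPACE-hard VASS of~\cite{DHR24}, this shows
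that PSPACE is the exact worst-case complexity of reachability in a
fixed VASS or weighted VASS.

The same upper bounds hold for branching systems. Bizi\`ere, Leroux and
Sutre~\cite{BLS26} proved that the reachability set of every branching
VASS is a \emph{section} of a VASS. That is, it is obtained from the
reachability set of some VASS by selecting states, requiring some
counters to be zero, and projecting those counters away.
Corollary~\ref{cor:cover} then gives:

\begin{cor}
The reachability set of every fixed branching VASS is in $\mathrm{NL}$
under unary encoding, and in $\mathrm{PSPACE}$ under binary encoding.
\end{cor}

\section{Conclusion}\label{sec:conc}

We have shown that in a fixed weighted VASS the length of a shortest run
is at most proportional to its displacement, its weight and its trace.
The very long runs behind the Ackermannian lower bound thus affect only
a constant that depends on the system. Weights are essential to the
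proof, since they record the exact effect on counters whose guards have
been dropped.

Our argument is by compactness and does not compute the constant $C$. It
gives no new upper bound when the system is part of the input, and the
results of~\cite{CO21,Ler21} show that $C$ has no primitive recursive
bound in the size of the system. It would be useful to know whether a
valid $C$ can be computed, and how it grows in each fixed dimension.

It is also natural to ask which extensions of VASS have linear runs.
VASS with nested zero tests and pushdown VASS are the first candidates.
For both, the flows of Section~\ref{sec:flows} would have to respect
additional constraints between distant times.

\end{document}
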